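# The free factor graph has finite asymptotic dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F$ be a free group of rank $n\ge 3$. The *free factor graph* $\mathcal F$ has as vertices the conjugacy classes of nontrivial proper free factors, with edges given by inclusion. It is an $\mathrm{Out}(F)$-analogue of the curve graph, and Bestvina and Feighn [BF] proved that it is hyperbolic.

**Previous results.** Bell and Fujiwara [BeF] proved that curve graphs have finite asymptotic dimension, and Bestvina and Bromberg [BB] gave a linear bound. Finiteness for curve graphs is a main ingredient in the proof of finiteness for mapping class groups [BBF].

The corresponding problem for $\mathcal F$ is posed by Bestvina, Horbez and Wade [BHW]. The best result I know of is theirs: the Gromov boundary $\partial\mathcal F$ has *topological* dimension at most $2n-2$. They also treat the co-surface (intersection) graph, and they propose bounding the capacity dimension of the boundary as a next step. On the dynamical side, Bestvina, Guirardel and Horbez [BGH] proved that $\mathrm{Out}(F)$ acts universally amenably on $\partial\mathcal F$. For mapping class groups, Przytycki and Sabok [PS] proved hyperfiniteness of the boundary orbit relation.

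**New results.** Put $N=8n^2(n-1)$. A map $q$ between hyperbolic graphs is *alignment preserving* if $q(b)$ is uniformly close to a geodesic $[q(a),q(c)]$ whenever $b$ lies on a geodesic $[a,c]$.

**Theorem A.** *The free factor graph has asymptotic dimension at most $2N-1$.*

*More generally, let $X$ be a hyperbolic graph with a coarsely Lipschitz, coarsely surjective, alignment preserving map $q:\mathcal F\to X$. There is a constant $c$ such that, for every $r\geq1$, $X$ has a cover by sets of diameter at most $cr$, at most $2N$ of which meet any given set of diameter at most $r$. The boundary $\partial X$, with a visual metric, has capacity dimension at most $N-1$.*

The co-surface graph is such an $X$ [DT2].

**Theorem B.** *The orbit equivalence relation of $\mathrm{Out}(F)$ on $\partial\mathcal F$ is hyperfinite, that is, an increasing union of Borel equivalence relations with finite classes.*

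I make no claim about the free and cyclic splitting graphs, or about $\mathrm{Out}(F)$ itself.

**The idea.** Pho-On [Ph] encodes a point at infinity of the arc graph by a ray that leaves a puncture and is asymptotic to a lamination. There are only finitely many such rays. An initial segment of one determines an initial segment of the infinite unicorn path, and so locates the point up to a given Gromov product.

A free group has no punctures, so we start our rays where two leaves merge in a Cayley tree. In combinatorics on words, these rays spell *left special* words. Their initial segments again locate points of $\mathcal F$. The main step, Proposition 7, shows that there are at most $N$ initial segments at every scale.

Related finiteness theorems for infinite leaves appear in [CH] and [EM]. Lemma 6 is akin to the unfolding principle of [BF]. The use of annuli in §5 follows [BeF], and the plan of §6 follows [PS].

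## 2. Folding paths

### Conventions

Fix a basis of $F$, with rose $R$ and Cayley tree $T$. Words are reduced, and $|u|$ is the length of a word $u$. A *factor* is a vertex of $\mathcal F$. Let $P$ be the set of rank one factors, viewed as primitive conjugacy classes up to inversion. It is 1-dense among the vertices of $\mathcal F$. For $w\in P$, let $\|w\|$ be its cyclically reduced length.

A factor $A$ *carries* a segment of $T$, or the word it spells, if a translate of the segment lies in the minimal subtree $T^A$. A word $u$ is *special* for $w\in P$ if $w$ carries $au$ and $bu$ for two different letters $a,b$.

A marked graph $G$ determines a set $\pi(G)\subset\mathcal F$ of diameter at most 4, consisting of the factors given by its proper connected subgraphs. We measure distances in $X$, after applying $q$. Fix $o\in q\pi(R)$. Write $H(A)=d(o,A)$, and write $(A\cdot B)$ for the Gromov product at $o$.

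Given a map from a graph to $R$ that is locally isometric on edges, two directions at a point lie in the same *gate* if they have the same image. A path is *legal* if its image is immersed. *Natural* vertices have valence at least 3, and natural edges are the arcs between them.

### The folding path of a primitive class

Fix $w\in P$. Consider finite graphs $G$ with a homotopy equivalence $G\to R$ sending edges to edges, in which $w$ is represented by a legal loop that crosses some edge exactly once. A subdivided rose for a basis containing a cyclically reduced representative of $w$ is an example. Choose such a $G$ with the fewest edges.

Every vertex of $G$ has at least two gates. Indeed, the legal loop avoids any vertex with one gate. We could fold all the edges at that vertex and delete the resulting hanging edge, contradicting minimality.

By [BF, Proposition 2.2], folding all illegal turns at unit speed gives a path of metric graphs $G_t$, $0\le t\le\omega$, from $G$ to $R$. Each has at least two gates at every point. Write $S_t$ for the universal covers, with maps $f_{st}:S_s\to S_t$ and $f_t:S_t\to T$. The maps $f_{st}$ send legal paths to legal paths. Let $V(t)$ be the volume of $G_t$, and let $\operatorname{sys}(t)$ be the length of its shortest essential loop.

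Skora's description of this path [BF, Lemma 2.3] says the following. If $x,y\in S_s$ and $f_s(x)=f_s(y)$, then

$$f_{st}(x)=f_{st}(y)\iff f_s([x,y])\subset \bar B(f_s(x),\,t-s).\tag{1}$$

The volume decreases at the rate $\iota(t)=\#\text{directions}-\#\text{gates}$, counted over the natural vertices of $G_t$. Since $\sum_v(\operatorname{val}v-2)=2n-2$, we have $1\le\iota(t)\le2n-2$ for $t<\omega$. Hence, for $s\le t$,

$$t-s\le V(s)-V(t)\le(2n-2)(t-s).\tag{2}$$

In particular $\omega-t\le V(t)$, and (1) gives bounded cancellation:

$$f_t(x)=f_t(y)\ \Longrightarrow\ f_t([x,y])\subset\bar B(f_t(x),V(t)).\tag{3}$$

### Projection to the folding path

Following [BF], let $\operatorname{left}(A)$ be the infimum of the times $t$ at which the minimal subtree $S_t^A$ contains a legal segment of length $3V(t)$. We use the following published results, whose constants depend only on $n$.

* The projection $\pi$ is coarsely Lipschitz, and $\pi(G_t)$ is a reparametrized quasigeodesic [BF, Corollary 3.5 and Theorem 9.3].
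* A primitive class crossing some edge of a marked graph $G'$ at most $k$ times is within $6k+13$ of $\pi(G')$ in $\mathcal F$ [BF, Lemma 3.3].
* The map $A\mapsto\pi(G_{\operatorname{left}(A)})$ is a coarsely Lipschitz coarse retraction of $\mathcal F$ onto the projected path [BF, §6]. It is uniformly close to closest point projection [DT1, Lemma 4.2, a consequence of BF, Proposition 7.2].

Thus $\pi(G_{\operatorname{left}(A)})$ is uniformly close to a centre of the triangle with vertices $A$, $w$ and $\pi(R)$. The map $q$ coarsely preserves centres.

Let $h(t)$ be the value of $H$ at a chosen factor in $\pi(G_t)$. We obtain a constant $D>0$, **independent of $w$**, with the following properties.

* **(H1)** If $s\le t$, then $h(t)\le h(s)+D$. The function $h$ comes within $D$ of every number in $[0,H(w)]$.
* **(H2)** For every factor $A$, $|(A\cdot w)-h(\operatorname{left}(A))|\le D$.
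* **(H3)** If $A\in\pi(G_t)$, then $|H(A)-h(t)|\le D$. If $z\in P$ has length at most $LV(t)$ in $G_t$, then $H(z)\le h(t)+D(L+1)$.
* **(H4)** For all factors, $(A\cdot B)\ge\min\{(A\cdot A'),(A'\cdot B)\}-D$.

Put $\Delta=(100n+3)D$. Write $s\ll t$ if $h(s)\ge h(t)+\Delta$. By (H1), this implies $s<t$.

## 3. Legal segments

A segment of $T$, or the word it spells, is *$t$-legal* if it is the image of a legal segment of $S_t$. It is then $t'$-legal for all $t'\ge t$. Everything carried by $w$ is $0$-legal.

**Lemma 1.** *Let $\gamma\subset S_t$ be a legal segment of length greater than $2V(t)$. Let $\gamma^\circ$ be obtained by removing length $V(t)$ from each end.*

1. *If $Z\subset S_t$ is a subtree and $f_t(\gamma)\subset f_t(Z)$, then $\gamma^\circ\subset Z$.*
2. *If $\gamma\subset S_t^A$, then $f_t(\gamma^\circ)\subset T^A$.*
3. *Let $\alpha$ be a unit speed legal path in $S_t$, and let $1\ne g\in F$. Suppose that $gf_t\alpha(x)=f_t\alpha(x+p)$ for all $x$ in an interval $I$ of length greater than $2V(t)$. Then $|p|\ge\operatorname{sys}(t)$.*

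*Proof.* (1) Let $x_\pm$ be the endpoints of $\gamma$, and choose $y_\pm\in Z$ with $f_t(y_\pm)=f_t(x_\pm)$. By bounded cancellation, the projection of $y_\pm$ to $\gamma$ is within $V(t)$ of $x_\pm$. So $[y_-,y_+]$ contains $\gamma^\circ$.

(2) Extend $\gamma$ to a line in $S_t^A$, and let $x$ be interior to $\gamma^\circ$. By bounded cancellation, no other point of the line maps to $f_t(x)$. Since $\gamma$ is legal, the two halves of the line map into different components of $T\setminus\{f_t(x)\}$. So $f_t(x)$ separates two ends of $T^A$, and therefore lies in $T^A$.

(3) By part (1), $\alpha(I+p)$ meets $g\alpha(I)$, say $\alpha(x+p)=g\alpha(x')$. Applying $f_t$ gives $x=x'$. Thus $g$ moves $\alpha(x)$ by $|p|$. ∎

**Lemma 2.** *Let $A$ be a factor.*

1. *If $A$ carries a $t$-legal segment of length $5V(t)$, then $(A\cdot w)\ge h(t)-2D$.*
2. *If $(A\cdot w)>h(t)+2D$, then $A$ carries a $t$-legal segment of length $V(t)$.*

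*Proof.* (1) Since $f_t(S_t^A)\supset T^A$, Lemma 1(1) gives $\operatorname{left}(A)\le t$. Apply (H1) and (H2).

(2) By (H1) and (H2), $\operatorname{left}(A)<t$. So for some $s<t$, the tree $S_s^A$ contains a legal segment of length $3V(s)$. Apply Lemma 1(2) and $V(s)\ge V(t)$. ∎

**Lemma 3.** *Suppose that $s\ll t$.*

1. *We have $V(s)\ge\operatorname{sys}(s)\ge100nV(t)$ and $t-s\ge50V(t)$.*
2. *The image in $G_t$ of any legal path in $G_s$ of length at least $6V(s)$ traverses every natural edge.*

*Proof.* (1) A shortest essential loop $z$ of $G_s$ is embedded, hence primitive, and $H(z)\ge h(s)-D$. Its length in $G_t$ is at most $\operatorname{sys}(s)$. If $\operatorname{sys}(s)<100nV(t)$, then (H3) gives $H(z)\le h(t)+(100n+1)D$. This contradicts $s\ll t$. The bound on $t-s$ follows from inequality (2).

(2) Suppose that the image does not traverse a natural edge $E$. After we remove length $V(t)$ from each end, it lies in one component of $G_t\setminus\operatorname{int}E$. After we remove another $V(t)$ from each end, it lies in the core of that component. This core defines a factor $A\in\pi(G_t)$.

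By Lemma 1(2), $A$ carries an $s$-legal segment of length $6V(s)-6V(t)\ge5V(s)$. Lemma 2 now gives
$$h(s)-2D\le(A\cdot w)\le H(A)\le h(t)+D,$$
a contradiction. ∎

**Lemma 4.** *If $2\lambda<\operatorname{sys}(t)$, then at most $2n$ geodesic segments of length $\lambda$ start at any given point of $S_t$.*

*Proof.* A ball of radius slightly larger than $\lambda$ embeds in $G_t$. Collapse the ball of radius $\lambda$ to a point. The valence of this point is the number of segments in question. The resulting graph has rank $n$ and no vertex of valence one, so all its valences are at most $2n$. ∎

## 4. Counting special words

A *leaf* $\ell$ is a unit speed parametrization, in either direction, of a translate of the axis of $w$ in $S_0$. Its images $\ell_t$ in $S_t$ and $\ell_T$ in $T$ are unit speed lines.

**Lemma 5.** *Suppose that $\ell_T=\ell'_T$ on $[0,b]$, where $b>2V(s)$. For each $t\ge s$ there is a least $\mu_t=\mu_t(\ell,\ell')\ge0$ such that $\ell_t(\mu_t)=\ell'_t(\mu_t)$. We have $\mu_t\le V(t)$, the lines $\ell_t,\ell'_t$ agree on $[\mu_t,b-V(t)]$, and*
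$$\mu_t=\max\{0,\ \mu_s-(t-s)\}.$$

*Proof.* Projecting to $T$ shows that $\ell_t[0,b]$ and $\ell'_t[0,b]$ can meet only at equal parameters. The parameters where they meet form an interval. By Lemma 1(1), this interval contains $[V(t),b-V(t)]$.

For $0\le x<\mu_s$, the geodesic from $\ell_s(x)$ to $\ell_s'(x)$ has image $\ell_T[x,\mu_s]$. By Skora's description (1), its endpoints are identified at time $t$ exactly when $\mu_s-x\le t-s$. ∎

So the point where two leaves merge moves at unit speed until it stops. The next lemma limits the routes by which moving points can arrive.

Fix $s<t$ and put $\tau=t-s$. An *$(s,t)$-bundle* is a finite set $B$ of at least two leaves such that:

* their images in $T$ agree on an interval $[0,b]$ with $b>2V(s)$;
* $\mu_t(\ell,\ell')$ has the same value $x>0$ for all distinct $\ell,\ell'\in B$.

The *vertex* of $B$ is $\ell_t(x)\in S_t$. The backward directions of its leaves at this vertex are distinct and lie in one gate. The *trail* of $B$ is the oriented segment $\ell_T[x,x+\tau]$. By Lemma 5, $\mu_s=x+\tau$ for every pair in $B$. In particular, the trail does not depend on the choice of $\ell\in B$.

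**Lemma 6.** *Let $B_1,\dots,B_p$ be $(s,t)$-bundles with $\sum_i(|B_i|-1)\ge2n-1$. Then for some $i\ne j$, a single element of $F$ takes the vertex and the trail of $B_i$ to those of $B_j$.*

*Proof.* Form a bipartite graph whose nodes are the indices $i$ and the directions at natural vertices of $G_t$. Join $i$ to the backward directions of the leaves of $B_i$. There are no multiple edges, and the directions in any one component lie in one gate. If this graph were a forest, counting its edges would give
$$\sum_i|B_i|\le p+\#\text{directions}-\#\text{gates}\le p+2n-2.$$
So it contains an embedded cycle.

Renumber so that the cycle passes through the indices $1,\dots,a$ in order, where $a\ge2$. Translate these bundles so that they have the same vertex $v\in S_t$. There are distinct leaves $\ell^i,m^i\in B_i$ such that $m^i$ and $\ell^{i+1}$ have the same backward direction at $v$, with indices taken mod $a$.

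Let $x_i$ be the parameter of the vertex in $B_i$. For small $\varepsilon>0$, define points of $S_s$ by
$$y_i=\ell^i_s(x_i-\varepsilon),\qquad y_i'=m^i_s(x_i-\varepsilon),\qquad z_i=\ell^i_s(x_i+\tau).$$
All the points $y_i,y'_i$ have the same image $y\in T$. The point $z_i$ is the only point of $[y_i,y_i']$ whose image is at distance $\tau+\varepsilon$ from $y$. The points $y'_i$ and $y_{i+1}$ are identified in $S_t$, so by (1) the segment $[y_i',y_{i+1}]$ maps into $\bar B(y,\tau)$.

Since $S_s$ is a tree, the piecewise geodesic path through $y_1',y_2,y_2',\dots,y_a',y_1$ contains $[y_1,y_1']$. In particular it contains $z_1$. By the previous paragraph, $z_1=z_j$ for some $j\ne1$. The trails of $B_1$ and $B_j$ are therefore both equal to $[f_t(v),f_s(z_1)]$. ∎

**Proposition 7.** *Suppose that $t_5\ll t_4\ll\dots\ll t_0$. Put $V_j=V(t_j)$, $k=\lceil5V_0\rceil$ and $K=\lceil3V_5\rceil$. The words of length at least $K$ that are special for $w$ have at most $N$ different prefixes of length $k$.*

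*Proof.* For each such word $u$, choose leaves $\ell,\ell'$ whose images in $T$ agree on $[0,|u|]$, spell $u$ there, and differ at $-1$. Put $\mu=\mu_{t_1}(\ell,\ell')\le V_1$. We use Lemma 3(1) throughout.

*Case 1: $\mu=0$.* Here $\ell_{t_1}(0)$ is a natural vertex, and there are at most $2n-2$ orbits of these. Since $2k<\operatorname{sys}(t_1)$, Lemma 4 gives at most $2n(2n-2)$ prefixes.

*Case 2: $\mu>0$.* Now $\{\ell,\ell'\}$ is a $(t_5,t_1)$-bundle. By Lemma 6, the trails of these bundles fall into at most $2n-2$ orbits. Fix one trail $J:[0,b]\to T$, where $b=t_1-t_5\ge50V_4$. Let $\mathcal L$ be the set of all leaves $m$ with $m_T|_{[0,b]}=J$.

**Claim.** *The points $m_{t_2}(0)$, for $m\in\mathcal L$, take at most $2n-1$ values.*

Suppose instead that $2n$ leaves give distinct points. By Lemma 5, they all agree in $S_{t_2}$ at parameter $V_2$. The segments $m_{t_2}[0,V_2]$ therefore form a finite rooted tree with $2n$ tips, all at distance $V_2$ from the root.

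At each point where this tree branches, choose one leaf through each branch pointing away from the root. This gives $(t_4,t_2)$-bundles $B_i$ with distinct vertices and with $\sum(|B_i|-1)=2n-1$. Their trails are $J[x_i,x_i+\tau]$, where $0<x_i\le V_2$ and $\tau=t_2-t_4\ge50V_3$.

By Lemma 6, there are $i\ne j$ and $g\in F$ with
$$gJ(x_i+x)=J(x_j+x)\qquad(0\le x\le\tau).$$
Also $g\neq1$, because it takes one vertex to a different one. Lemma 1(3), at time $t_3$, gives $|x_i-x_j|\ge\operatorname{sys}(t_3)>V_2$. This contradiction proves the claim.

Since $2(V_1+1)<\operatorname{sys}(t_2)$, the claim and Lemma 4 show that there are at most $2n(2n-1)$ different segments $m_T[-V_1-1,0]$ with $m\in\mathcal L$. They form a tree rooted at $J(0)$. So there are at most $2n(2n-1)$ points at which two of them separate.

Now let $u$ be a special word whose trail lies in the orbit of $J$. After translating and shifting parameters, its two leaves lie in $\mathcal L$ and separate in $T$ at parameter $-\mu$. The prefix of $u$ of length $k$ is read along the geodesic from that separation point to $J(b)$. So the separation point determines the prefix.

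The total number of prefixes is at most
$$2n(2n-2)+(2n-2)\cdot2n(2n-1)=N.\qquad∎$$

## 5. Proof of Theorem A

For a word $u$ carried by some member of $P$, define
$$\operatorname{depth}(u)=\inf\{(z\cdot z'): z,z'\in P\text{ both carry }u\}.$$
This number is finite, and it does not depend on any folding path. Put $C=14(\Delta+2D)$.

**Proposition 8.** *Let $m\ge0$, and let $w\in P$ satisfy $H(w)\ge m+C$. There are integers $k\le K$ and a word $e$ with the following properties.*

* **(a)** *Every word of length $k$ carried by $w$ has depth at least $m$.*
* **(b)** *The words of length at least $K$ that are special for $w$ have at most $N$ prefixes of length $k$.*
* **(c)** *The word $e$ contains subwords $au$ and $bu$, where $a\ne b$ are letters and $|u|\ge K$.*
* **(d)** *If $w'\in P$ and $(w\cdot w')\ge m+C$, then $w'$ carries $e$. Moreover, every word of length $6\|w'\|$ carried by $w$ contains $e^{\pm1}$.*

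*Proof.* By (H1), choose times $t_0,\dots,t_{12}$ with $h(t_j)$ within $D$ of $m+(j+1)(\Delta+2D)$. Then $t_{j+1}\ll t_j$. Put $V_j=V(t_j)$, and take $k,K$ as in Proposition 7. This gives (b). Property (a) follows from Lemma 2(1) at time $t_0$, together with (H4).

For $j\ge1$, take a longest natural edge of $G_{t_j}$. Let $e_j$ be the word spelled by the complete edges in the image in $T$ of a lift of this edge. There are at most $3n-3$ natural edges, so
$$|e_j|\ge V_j/(3n)-2\ge30V_{j-1}.$$
By Lemma 3(2), every $t_{j+1}$-legal word of length at least $6V_{j+1}$ contains $e_j^{\pm1}$. Set $e=e_9$.

(c) The last $3\lceil6V_7\rceil\le21V_7$ letters of $e$ contain three disjoint occurrences of $e_6^{\pm1}$. Two of them have the same sign. Let $p$ be their offset, so that $0<p\le21V_7$. Extend both occurrences to the left for as long as they agree.

If the first reaches the start of $e$, then $e$ has a prefix with period $p$ and length at least $30V_8-21V_7>p+2V_8$. Lemma 1(3) then gives $p\ge\operatorname{sys}(t_8)>21V_7$, which is false. So the extension stops at two different letters. The resulting word $u$ has length at least $|e_6|\ge K$.

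(d) We have $m+C>h(t_{12})+2D$. By Lemma 2(2), $w'$ carries a $t_{12}$-legal segment of length $V_{12}$. This segment contains a $t_{10}$-legal word of length at least $6V_{10}$, and hence contains $e^{\pm1}$.

The same segment has period $\|w'\|$. If $\|w'\|<V_{10}$, then Lemma 1(3) at time $t_{11}$ gives $\|w'\|\ge\operatorname{sys}(t_{11})>V_{10}$, a contradiction. So $6\|w'\|\ge6V_{10}$, which proves the last assertion. ∎

Fix $m$. For each $w\in P$ with $H(w)\ge m+C$, fix $k_w,K_w,e_w,u_w$ as in Proposition 8. By (d) with $w'=w$, the class $w$ carries $u_w$. Define $\operatorname{tag}_m(w)$ to be the shortest prefix of $u_w$ of depth at least $m$. It exists by (a).

**Proposition 9.**

1. *If $\operatorname{tag}_m(w)=\operatorname{tag}_m(w')$, then $(w\cdot w')\ge m$.*
2. *If $Y\subset P$ and $(w\cdot w')\ge m+C$ for all $w,w'\in Y$, then $\operatorname{tag}_m$ takes at most $N$ values on $Y$.*

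*Proof.* Part (1) holds because both classes carry the tag.

For (2), choose $w\in Y$ with $K_w$ minimal. For every $w'\in Y$, the class $w$ carries $e_{w'}$ by (d). Thus $u_{w'}$ is special for $w$, and its length is at least $K_{w'}\ge K_w$. By (b), these words have at most $N$ prefixes of length $k_w$. By (a), each such prefix has depth at least $m$, so it determines $\operatorname{tag}_m(w')$. ∎

*Proof of Theorem A.* Since $q(P)$ is coarsely dense in $X$, it suffices to cover $P$. Given $r\geq 1$, put $L=r+C$. Take $\{H<L\}$ as one member of the cover. For $i\ge0$, partition the annulus
$$P_i=\{w\in P:(i+1)L\le H(w)<(i+2)L\}$$
into the fibres of $\operatorname{tag}_{iL}$. By Proposition 9(1), each fibre has diameter at most $2(i+2)L-2iL=4L$.

A set of diameter at most $r$ meets at most two annuli, counting $\{H<L\}$ as one. Its points in $P_i$ have pairwise Gromov products at least $(i+1)L-r=iL+C$. By Proposition 9(2), it meets at most $N$ fibres in each annulus. This gives the required cover, and hence $\operatorname{asdim}X\le2N-1$.

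A visual metric on $\partial X$ is comparable to $a^{-(\xi\cdot\xi')}$ for some $a>1$. Give each $\xi\in\partial X$ the $m$-tag of some $w\in P$ with $(w\cdot\xi)$ sufficiently large. By Proposition 9, the fibres have diameter at most $c_1a^{-m}$, and a set of diameter at most $c_2a^{-m}$ meets at most $N$ of them. The constants $c_1,c_2>0$ do not depend on $m$. So the capacity dimension is at most $N-1$. ∎

## 6. Infinite rays and the proof of Theorem B

Now take $X=\mathcal F$. A *lamination* is a nonempty closed set of oriented lines in $T$ that is invariant under $F$ and under reversal. In this section its lines are called leaves. A lamination is determined by the words its leaves contain. Laminations form a compact metrizable space, in which convergence means eventual agreement of the words of each length. The group $\mathrm{Aut}(F)$ acts on this space by homeomorphisms. Let $L(w)$ be the lamination formed by the axes of the conjugates of $w$.

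A word $u$ is special for a lamination if the lamination contains $au$ and $bu$ for distinct letters $a,b$. A *special ray* is a right-infinite word all of whose prefixes are special.

The existence of a minimal lamination attached to a boundary point is known (see [BR]). We derive the form we need directly.

**Lemma 10.** *For each $\xi\in\partial\mathcal F$ there is a lamination $\Lambda(\xi)$ that is the unique minimal sublamination of every limit $\lim L(w_i)$ with $w_i\in P$ and $w_i\to\xi$. The map $\xi\mapsto\Lambda(\xi)$ is Borel and equivariant.*

*The lamination $\Lambda(\xi)$ has no periodic leaf, and it has between $1$ and $N$ special rays. Laminations of distinct boundary points have no ray in common.*

*Proof.* Let $w_i\to\xi$ and $L(w_i)\to L$. Fix $m$, and apply Proposition 8 to $w_i$ for large $i$. In (d), take $w'$ to be one fixed, sufficiently late term of the sequence. This bounds $|e|$, and hence $k$ and $K$, independently of $i$. Along a subsequence these data are constant. Call them $e^m,k^m,K^m$.

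By (d), every sufficiently long word of $L$ contains $(e^m)^{\pm1}$. Also by (d), $e^m$ is a word of every other such limit $L'$ at $\xi$. By (a), we have $|e^m|\ge k^m\to\infty$ as $m\to\infty$, since words of bounded length have bounded depth.

Let $\Lambda\subset L$ be minimal. It contains every $e^m$. By minimality, each of its words occurs, up to inversion, in $e^m$ for large $m$. So its words are exactly the subwords of the words $(e^m)^{\pm1}$. Hence $\Lambda$ is unique and lies in every $L'$. This defines $\Lambda(\xi)$. The map is equivariant by its characterization, and it is Borel because its graph is analytic.

By (c), $\Lambda(\xi)$ has arbitrarily long special words. So it is not a periodic lamination, and by minimality it has no periodic leaf. By König's lemma it has a special ray. If it had $N+1$ special rays, they would have distinct prefixes of length $k^m$ for large $m$. Their prefixes of length $K^m$ would be special for $w_i$ for large $i$, contradicting (b).

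Finally, by (a), the prefixes of any ray in $\Lambda(\xi)$ have depth tending to infinity. If that ray also lies in $\Lambda(\xi')$, then $(\xi\cdot\xi')=\infty$. ∎

By compactness, for each $p$ the words of $\Lambda(\xi)$ with period $p$ have bounded length. We refer to this as *aperiodicity*.

Call $\eta\in\partial F$ a *singular end* of $\xi$ if two distinct leaves of $\Lambda(\xi)$ end at $\eta$. By Lemma 10, singular ends exist, they form at most $N$ orbits under $F$, and each of them determines $\xi$.

Every vertex at which two leaves ending at $\eta$ merge is the start of a special ray. Distinct vertices give distinct special rays, since otherwise a nontrivial element of $F$ would fix $\eta$, contradicting aperiodicity. So only finitely many leaves end at $\eta$. Their intersection is a ray $\rho:[0,\infty)\to T$.

We now attach to $\eta$ a sequence in $F$ that plays the role of the infinite unicorn path. For integers $i\ge1$, put
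$$R_i=\{g\ne1:\ g\rho[0,i]\text{ is an oriented subpath of }\rho\}.$$
These sets decrease with $i$, and they are nonempty by minimality. Order $R_i$ by the position of $g\rho(0)$ along $\rho$, and let $g_i$ be its first element. By aperiodicity, both the position of $g_i$ and the least gap between positions in $R_i$ tend to infinity. In particular $g_i\to\eta$.

A *run* is a maximal interval of indices on which $g_i$ is constant.

**Lemma 11.** *The lengths of runs are unbounded, and only finitely many lengths occur infinitely often.*

*Proof.* If a run ends at $i$, then the word $\rho[0,i]$ has two right extensions, so its inverse is special.

Suppose that runs of length $b$ occur infinitely often. Take limits of the inverses of $\rho[0,i+b]$ and $\rho[0,i]$ at consecutive ends of runs. This gives two special rays, one obtained from the other by deleting $b$ letters. By aperiodicity, each ordered pair of special rays allows at most one $b$. So there are finitely many such $b$.

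If run lengths were bounded, the same argument applied to $N+1$ consecutive ends of runs would give $N+1$ distinct special rays. ∎

Let $b_0\ge0$ be least such that each length greater than $b_0$ occurs only finitely often. Let $\sigma(\eta)\in F^{\mathbb N}$ list, in order, the values of $g_i$ on the runs longer than $b_0$. The lengths of these runs tend to infinity, and $\sigma(\eta)$ converges to $\eta$.

**Lemma 12.** *For $\Phi\in\mathrm{Aut}(F)$, the sequences $\Phi\sigma(\eta)$ and $\sigma(\Phi\eta)$ have a common tail.*

*Proof.* Use primes for the objects attached to $\Phi\eta$. A $\Phi$-equivariant quasi-isometry of $T$ takes $\rho(i)$ uniformly close to $\rho'(\theta(i))$, for some quasi-isometry $\theta$ of $\mathbb N$.

Let $i$ be large, and let $g\in R_i$ have position $p$. Since $T$ is a tree, there is a constant $c$, independent of $i$ and $g$, such that $\Phi(g)\rho'[c,\theta(i)-c]$ is an oriented subpath of $\rho'$ starting within a bounded distance of $\rho'(\theta(p))$.

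For large $j$, every leaf of $\Lambda(\Phi\xi)$ containing $\rho'[c,j]$ also contains $\rho'[0,j]$. Otherwise a limit of such leaves would end at $\Phi\eta$ without containing $\rho'$. Apply this to the $\Phi(g)^{-1}$-translate of a leaf containing $\rho'$. Since $\theta(p)$ is large, we conclude that $\Phi(g)\in R'_{\theta(i)-c}$.

Apply the same argument to $\Phi^{-1}$ and enlarge $c$. For all large $i$ we obtain
$$R'_{\theta(i)+c}\subset\Phi(R_i)\subset R'_{\theta(i)-c}.$$
Moreover, $\Phi$ preserves the order on $R_i$ for large $i$, because the gaps between positions are large.

Suppose that $g$ is the value on a late, long run $[i_1,i_2]$. It is the first element of both $R_{i_1}$ and $R_{i_2}$. For $\theta(i_1)+c\le j\le\theta(i_2)-c$, we have
$$\Phi(R_{i_2})\subset R'_j\subset\Phi(R_{i_1}),$$
and therefore $g'_j=\Phi(g)$. So $\Phi$ maps a tail of $\sigma(\eta)$ into $\sigma(\Phi\eta)$, preserving order. The same holds for $\Phi^{-1}$, which proves the lemma. ∎

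*Proof of Theorem B.* We use two standard facts about countable Borel equivalence relations.

* Such a relation is hyperfinite if it is Borel reducible to the relation of having a common tail (allowing a shift) on $Z^{\mathbb N}$, for a standard Borel space $Z$ [DJK, Theorems 5.1 and 8.1].
* If $E'\subset E$, the relation $E'$ is hyperfinite, and each $E$-class contains finitely many $E'$-classes, then $E$ is hyperfinite [JKL, Proposition 1.3].

Let $E$ be the orbit relation on the Polish space $\partial\mathcal F$. Let $\eta_\xi\in\partial F$ be the lexicographically first special ray of $\Lambda(\xi)$, read from the identity. It is a singular end. Both $\eta_\xi$ and $\sigma(\eta_\xi)$ are defined from the words of $\Lambda(\xi)$ using countable quantifiers, so they are Borel functions of $\xi$.

Declare $\xi\,E'\,\xi'$ if $\Phi\eta_\xi=\eta_{\xi'}$ for some $\Phi\in\mathrm{Aut}(F)$. A singular end determines its boundary point, so $E'\subset E$. Each boundary point has at most $N$ orbits of singular ends, so each $E$-class contains at most $N$ classes of $E'$. By Lemma 12 and the convergence $\sigma(\eta)\to\eta$, we have $\xi\,E'\,\xi'$ exactly when an automorphism takes a tail of $\sigma(\eta_\xi)$ to a tail of $\sigma(\eta_{\xi'})$.

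Two sequences $(a_j),(b_j)\in F^{\mathbb N}$ lie in the same diagonal $\mathrm{Aut}(F)$-orbit if and only if their initial segments of each finite length do. To see this, embed $F$ in $\mathrm{SL}_2(\mathbb Z)$. By Hilbert's basis theorem, the system of equations $\Phi(a_j)=b_j$ in the images of the generators is equivalent to a finite subsystem.

The list of orbits of initial segments is therefore a Borel complete invariant $\kappa:F^{\mathbb N}\to Z$, where $Z$ is a product of countable sets. Send $\xi$ to the sequence of values of $\kappa$ on the successive tails of $\sigma(\eta_\xi)$. This is a Borel reduction of $E'$ to the common tail relation on $Z^{\mathbb N}$. So $E'$ is hyperfinite, and hence so is $E$. ∎
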